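# The Limits of Strongly Polynomial Algorithms for Markets and Convex Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear programs and linear exchange markets can be solved in strongly polynomial time. We show that, if integer factoring is hard, neither result survives the introduction of curvature. For a fixed closed convex semialgebraic set $K$ defined over $\mathbb Q$, feasibility of linear constraints over copies of $K$ can be decided with polynomially many arithmetic operations if and only if $K$ is a polyhedron. In particular, semidefinite feasibility has no strongly polynomial algorithm and is not in P in the Blum–Shub–Smale model. Among markets with CES utilities of rational exponent, including Leontief utilities, only the linear and Cobb–Douglas cases are strongly polynomial.

We also locate the unavoidable dependence on the encoding length $L$. Every linear inequality in the optimal utilities of an Eisenberg–Gale program can be decided exactly with $\mathrm{poly}(n)\log^2L$ arithmetic operations. Under the factoring hypothesis, $\mathrm{poly}(n)(\log L)^{1-\varepsilon}$ operations do not suffice.

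## 1 Introduction

Many market equilibria are optimal solutions of convex programs and can be approximated in polynomial time. For linear utilities much more is known. Orlin [19] gave a strongly polynomial algorithm for Fisher markets, and Garg and Végh [12] gave one for exchange markets. In 2026, OpenAI [18] obtained a strongly polynomial algorithm for linear programming, which was later made faster by Li, Tang and Fang [16]. This paper asks how far into convex optimization such algorithms can reach.

**Strongly polynomial algorithms and irrational convex programs.** An algorithm on $N$ rational numbers is *strongly polynomial* if it performs $\mathrm{poly}(N)$ additions, subtractions, multiplications, divisions and comparisons, and all its numbers have polynomial size [13].

Such an algorithm cannot output an irrational number. Attention has therefore centred on Vazirani's *rational convex programs* [24], such as the program of Devanur, Garg and Végh [9] for exchange markets. Garg and Végh [12] close by asking for a broader class of convex programs that contains this one and still admits a strongly polynomial algorithm.

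Irrationality is no obstacle to answering *discrete* questions: whether a system is feasible, which goods remain unsold, or which arcs carry flow. The best-known such question is semidefinite feasibility. Ramana [21] placed it in $\mathrm{NP}\cap\mathrm{coNP}$ in the Blum–Shub–Smale (BSS) model [4] of real computation. Whether it is in P in that model has been a long-standing question; see also Porkolab and Khachiyan [20].

**Model.** As in the linear programming results [16, 18], input numbers are accessed only through the four arithmetic operations and comparisons. An algorithm cannot extract roots, and it cannot read the numerator and denominator of an input separately. Our main lower bounds assume that factoring is hard for polynomial-size circuits. They place no restriction on space.

**Earlier lower bounds and exact algorithms.** Bajaj [2] used Galois theory to show that certain optima cannot be written in radicals. Hochbaum [14] showed that optimal solutions of nonquadratic convex programs cannot in general be approximated in strongly polynomial time. Both results concern numerical output.

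For decision problems, Cucker [7] and Cucker, Shub and Smale [8] derived lower bounds in restricted models from the degree of an irreducible boundary. Shub and Smale [22] related P versus NP over $\mathbb C$ to polynomials with many integer roots, and Lipton [17] related such polynomials to factoring. We build on the arguments of these four papers.

On the algorithmic side, Tiwari [23] compared sums of square roots exactly by Newton's method, with an operation count that grows with the encoding length.

### 1.1 Overview of the results

Under the factoring hypothesis, we prove two classifications.

- Among closed convex semialgebraic sets defined over $\mathbb Q$, only polyhedra give a feasibility problem solvable with $\mathrm{poly}(N)$ operations (Theorem 3.1).
- Among CES markets with rational exponent, including the Leontief limit, only the linear and Cobb–Douglas markets are strongly polynomial (Theorem 3.2).

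The second result also rules out the most obvious candidate for the class sought in [12]. The program of [9] minimizes a linear function plus relative entropy terms $p\log(p/\beta)$ under linear constraints. Programs of this form include the Eisenberg–Gale program of a Leontief market.

The lower bounds share one proof. An algorithm must compute a nonzero polynomial that vanishes on the boundary between yes- and no-instances. We arrange that this boundary is one real branch of a hypersurface with exponentially many branches, and the polynomial has to vanish on all of them. Modulo a small prime, the branches cover almost every point. Modulo a large prime, the polynomial rarely vanishes. At some intermediate size it tells primes apart, and a gcd computation then factors their product.

We complement this with an algorithm for all Eisenberg–Gale programs (Theorem 3.3). Its approximate version needs $\mathrm{poly}(n)(\log\log(W/\varepsilon))^2$ operations for relative error $\varepsilon$, whatever the constraints are. Here $W$ is the largest ratio of two budgets. The algorithm extrapolates the central path on a logarithmic scale and tests each prediction with a linear program. A success doubles the length of the next jump, and a failure halves one of $2n$ potentials.

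Section 2 fixes notation. Section 3 states the theorems and derives them from four ingredients, which are proved in Sections 4–7. Section 8 discusses what remains open.

## 2 Preliminaries

The *size* of a rational number is the total bit length of its numerator and denominator. We write $L$ for the total size of the input, and $\|\cdot\|$ for the Euclidean norm. Logarithms in running times are binary.

**Computation trees.** For a fixed number of inputs, an algorithm with $T$ operations unfolds into a finite *computation tree* of depth $O(T)$. A node either applies $+,-,\times,\div$ to inputs, constants or earlier results, or branches on a sign. We require correctness, and no division by zero, on rational instances only.

A *plain* tree is deterministic and uses only the constants $0$ and $1$. A general tree may also use a fixed finite list of real constants, and may toss coins and err with probability less than $1/2$. Our lower bounds allow a different tree for each number of inputs.

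A *straight-line program* applies $+,-,\times$ to variables and the constant $1$. A program of length $s$ computes a polynomial of degree at most $2^s$ whose coefficients have absolute value at most $2^{2^s}$.

**Hypotheses.** We use the standard nonuniform factoring assumption.

> **(F)** Let $p,q$ be independent, uniformly random primes at most $2^\ell$. For every family of Boolean circuits of size $\mathrm{poly}(\ell)$, the probability of recovering $p$ or $q$ from $pq$ tends to $0$.

The *$\tau$-conjecture* [22] states that a nonzero univariate polynomial with a straight-line program of length $s$ has at most $\mathrm{poly}(s)$ integer roots.

**Linear programming.** We use the following result as a black box.

**Theorem 2.1** ([18]; [16, Theorem 1]). *A linear program with real data can be solved, or found infeasible or unbounded, with a number of arithmetic operations polynomial in the numbers of variables and constraints. On rational data, all intermediate numbers have polynomial size.*

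**Markets.** A *Fisher market* consists of goods with supplies, and buyers with budgets and utility functions. In an equilibrium, every buyer gets an optimal affordable bundle, no good is oversold, and goods with positive price are sold out. A Fisher market is the exchange market in which each agent owns a share of every good proportional to her budget. Our lower bounds therefore apply to exchange markets too.

A *CES utility* with exponent $\rho\le1$ has the form $(\sum_j\alpha_jx_j^\rho)^{1/\rho}$. The case $\rho=1$ is linear. The limits $\rho=0$ and $\rho=-\infty$ are the Cobb–Douglas and Leontief utilities.

An *Eisenberg–Gale program* has the form
$$\max\ \sum_{j\in J}w_j\log x_j\quad\text{s.t.}\quad Ax=b,\ x\ge0. \tag{EG}$$
Here $w_j>0$, and $A$ has at most $n$ rows and $n$ columns. The feasible region is bounded and contains a point with $x_J>0$. The optimal *utility vector* $x_J^*$ is unique. These programs describe the equilibria of Fisher markets with homogeneous piecewise linear concave utilities [11], as well as Nash bargaining over polytopes.

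## 3 The overall argument

For a fixed set $K\subseteq\mathbb R^d$, the problem $\mathrm{Feas}(K)$ asks whether given linear inequalities have a solution in $K\times\dots\times K$. The number of factors is part of the input.

**Theorem 3.1.** *Assume (F). Let $K$ be a closed convex semialgebraic set defined over $\mathbb Q$. Then $\mathrm{Feas}(K)$ can be decided with $\mathrm{poly}(N)$ arithmetic operations if and only if $K$ is a polyhedron.*

*In particular, feasibility of semidefinite, second-order cone and convex quadratically constrained programs has no strongly polynomial algorithm, and is not in P in the BSS model. For these three problems, the $\tau$-conjecture can replace (F).*

**Theorem 3.2.** *Assume (F). None of the following can be decided with $\mathrm{poly}(N)$ arithmetic operations.*

1. *For any fixed rational $\rho<1$ with $\rho\ne0$: whether a given good has equilibrium price at least $1$ in a CES Fisher market.*
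2. *Whether a given good is sold out in a Leontief Fisher market with equal budgets and $0/1$ coefficients.*
3. *Whether a given arc carries flow in a minimum-cost flow problem with convex cubic costs.*

Equilibria for $\rho=1$ and $\rho=0$ can be found in strongly polynomial time [10, 12], so the classification by $\rho$ is complete. Part 3 contrasts with Végh's strongly polynomial algorithm for separable quadratic costs [25].

**Theorem 3.3.** *Given (EG), a rational vector $h$ and a rational number $\theta$, consider the problem of finding the sign of $h^\top x^*_J-\theta$.*

1. *An algorithm that is told $L$ can solve it with $\mathrm{poly}(n)\log^2L$ arithmetic operations. Hence the problem is in $\mathrm P^{\mathrm{PosSLP}}$.*
2. *Assuming (F), for no $\varepsilon>0$ can it be solved by plain trees of depth $\mathrm{poly}(n)(\log L)^{1-\varepsilon}$.*

Part 1 counts operations only, and its numbers may have exponential size.

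The last theorem needs no hypothesis. It excludes algorithms whose numbers grow only linearly in $L$.

**Theorem 3.4.** *Consider $\mathrm{Feas}(K)$ for a nonpolyhedral $K$ as above, or any problem in Theorem 3.2. No family of plain trees, of any depths, solves it while keeping all numbers of size at most $\mathrm{poly}(N)\cdot L$.*

### 3.1 Sums of algebraic functions

Let $U\subseteq\mathbb R^r$ be an open box with rational corners. Let $g:U\to\mathbb R$ be analytic and algebraic over $\mathbb Q(a)$.

Factor a polynomial equation for $g$ over $\overline{\mathbb Q}$. By analyticity, one factor $F$ satisfies $F(a,g(a))=0$ on all of $U$. This factor is irreducible over $\mathbb C$, and we may take its coefficients in the ring of integers $\mathcal O$ of a number field. Write
$$F(a,y)=f(a)y^\delta+(\text{terms of lower degree in }y).$$
We call $g$ *irrational* if $\delta\ge2$, that is, if $g$ is not a rational function.

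**Definition 3.5.** An instance of $\mathrm{Sum}_n(g)$ consists of rational $a_1,\dots,a_n\in U$, rational $w_1,\dots,w_n\in(1,2)$, and a rational $b\neq\sum_iw_ig(a_i)$. The task is to decide whether $b<\sum_iw_ig(a_i)$.

An *annihilator* is a nonzero polynomial in $\mathbb Z[a,w,b]$ that vanishes on
$$\Gamma_n=\Big\{\Big(a,w,\sum_iw_ig(a_i)\Big):\ a\in U^n,\ w\in(1,2)^n\Big\}.$$

> *Example.* Let $g(a)=\sqrt a$ and $n=2$. The polynomial $b^4-2(w_1^2a_1+w_2^2a_2)b^2+(w_1^2a_1-w_2^2a_2)^2$ is an annihilator. It vanishes on all four branches $b=\pm w_1\sqrt{a_1}\pm w_2\sqrt{a_2}$, although only one of them separates yes-instances from no-instances.

From now on $g$ is a fixed irrational function. Implied constants may depend on $g$ and on the real constants of the algorithm.

**Lemma 3.6.**

1. *If a tree of depth $T$ solves $\mathrm{Sum}_n(g)$, then some annihilator has a straight-line program of length $O(T)$.*
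2. *There is a constant $C$ such that, for a plain tree, the same holds if the tree is only correct on instances of size at most $2^{C(T+n)}$.*
3. *A plain tree that solves $\mathrm{Sum}_n(g)$ computes a number of size at least $(\delta^n/2-o(1))L$, on a sequence of instances with $L\to\infty$.*

**Theorem 3.7.** *There is a constant $k$ such that the following holds for all large $n$. Suppose an annihilator has a straight-line program of length at most $s$, where $s\ge n$. Then, for some $\ell$ with $n/(2k)\le\ell\le3s$, a circuit of size $\mathrm{poly}(s)$ factors the product of two random primes at most $2^\ell$ with probability at least $1/(6k)$.*

**Lemma 3.8.** *For each problem in Theorem 3.4 there is an irrational $g$ such that $\mathrm{Sum}_n(g)$ reduces to it with $\mathrm{poly}(n)$ operations. The number $b$ occurs once in the new instance, and all other data are independent of $b$ and of polynomial size.*

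**Theorem 3.9.** *Let $W=\max_{i,j\in J}w_i/w_j$ and $0<\varepsilon<1$. With $\mathrm{poly}(n)(\log\log(4W/\varepsilon))^2$ arithmetic operations, one can find a feasible solution $x$ of (EG) such that $|x_j^*/x_j-1|\le\varepsilon$ for all $j\in J$.*

### 3.2 Proofs of the main theorems

*Proof of Theorems 3.1, 3.2 and 3.4.* If $K$ is a polyhedron, then $\mathrm{Feas}(K)$ is a linear program, and Theorem 2.1 applies. The facets of $K$ need only finitely many constants.

In all other cases, suppose that $\mathrm{poly}(N)$ operations suffice. Lemmas 3.8 and 3.6(1) give annihilators with programs of length $\mathrm{poly}(n)$. Theorem 3.7 then contradicts (F) for infinitely many $\ell$. Theorem 3.4 follows from Lemmas 3.8 and 3.6(3).

The three named problems can all express the constraint $y^2\le a$, so they solve $\mathrm{Sum}_n(\sqrt a)$. Let $P$ be an annihilator with a program of length $s\ge n$. The identity
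$$P\Big(y_1^2,\dots,y_n^2,\,w,\,\sum_iw_iy_i\Big)=0$$
holds on an open set. Hence it holds for all $y$ and $w$, and in particular after changing signs of the $y_i$.

Choose integers $y_i,w_i$ with $O(s)$ bits such that $P(y^2,w,\cdot)\neq0$ and the $2^n$ sums $\sum_i\pm w_iy_i$ are distinct. This is possible because we only have to avoid the zeros of one nonzero polynomial of degree $2^{O(s)}$. The resulting univariate polynomial has $2^n$ integer roots and a program of length $O(ns)$. If $s=\mathrm{poly}(n)$, this contradicts the $\tau$-conjecture. $\square$

*Proof of Theorem 3.3.* (1) Through the optimality conditions, $\xi=h^\top x_J^*-\theta$ is the unique real solution of an existential formula. The formula has $O(n)$ variables, degree two, and integer coefficients of size $O(L)$.

By quantifier elimination [3, Theorem 14.16], $\xi$ is a root of a nonzero integer polynomial with coefficients of size $L2^{O(n)}$. The same holds for each $x^*_j$ with $j\in J$. Thus $x_j^*\le2^{L2^{O(n)}}$, and either $\xi=0$ or $|\xi|\ge2^{-L2^{O(n)}}$.

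Theorem 3.9, applied with a suitable $\varepsilon=2^{-L2^{O(n)}}$, therefore determines the sign of $\xi$. This $\varepsilon$ is obtained by $O(n+\log L)$ squarings. Polynomial-time computation with unit-cost rational arithmetic is captured by $\mathrm P^{\mathrm{PosSLP}}$ [1].

(2) In a Leontief market, the amount sold of a good is a linear function of the utilities. So the assumed trees solve $\mathrm{Sum}_n(g)$ on instances of size at most $L$, with depth $T\le n^c(\log L)^{1-\varepsilon}$ for some constant $c$.

Take $\log L=n^{c'}$ for a large constant $c'$. Then $C(T+n)\le\log L$ and $T=\mathrm{poly}(n)$. Lemma 3.6(2) and Theorem 3.7 contradict (F). $\square$

## 4 Annihilators and computation trees

This section proves Lemma 3.6. We first show that an annihilator vanishes on every branch.

**Lemma 4.1.**

1. *The $\delta^n$ products $\prod_ig(a_i)^{m_i}$ with $0\le m_i<\delta$ are linearly independent over $\mathbb C(a,w)$.*
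2. *If $P$ is an annihilator, then for some $M$ the polynomial*
$$\prod_if(a_i)^M\cdot P\Big(a,w,\sum_iw_iy_i\Big)$$
*lies in the ideal of $\mathcal O[a,w,y]$ generated by $F(a_1,y_1),\dots,F(a_n,y_n)$.*
3. *Every annihilator has degree at least $\delta^n$ in $b$.*

*Proof.* (1) Let $R(a,w,y)$ be a polynomial of degree less than $\delta$ in each $y_i$ that vanishes under the substitution $y_i=g(a_i)$. Fix real values of $w$ and of $a_2,\dots,a_n$. What remains is a polynomial in $(a_1,y_1)$ that vanishes on the graph of $g$. It is zero, because $F$ is the minimal polynomial of $g$ over $\mathbb C(a_1)$. Now apply induction to the coefficients of $R$, viewed as a polynomial in $(a_1,y_1)$.

(2) Divide by each $F(a_i,y_i)$ with respect to $y_i$, multiplying by powers of $f(a_i)$ to stay in $\mathcal O[a,w,y]$. The remainder is a polynomial $R$ as in (1), so it is zero.

(3) For generic complex $(a,w)$, each $F(a_i,\cdot)$ has $\delta$ distinct roots, and the $\delta^n$ resulting sums $\sum_iw_iy_i$ are distinct. By (2), they are all roots of $P(a,w,\cdot)$. $\square$

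*Proof of Lemma 3.6(1).* Represent each value in the tree as a quotient of two polynomials in the input, without cancelling common factors. Each operation of the tree costs at most four ring operations. Let $\mathcal P$ be the finite set of nonzero numerators and denominators, taken over all nodes and all coin tosses.

Suppose no member of $\mathcal P$ vanishes identically on $\Gamma_n$. Since $\Gamma_n$ is a connected analytic manifold, it has a point at which no member vanishes. On a small ball around this point, all members have constant sign. For each outcome of the coins, all instances in the ball then follow the same path. But the ball contains both yes- and no-instances, a contradiction.

So some $P\in\mathcal P$ vanishes on $\Gamma_n$. If the tree has no real constants, we are done.

Otherwise we eliminate the constants in the standard way [4]. We may assume that they are algebraically independent numbers $t_1,\dots,t_u$, together with one number $\eta$ that is integral over $\mathbb Z[t]$. Write all polynomials in the basis $1,\eta,\eta^2,\dots$ over $\mathbb Z[t,a,w,b]$. This costs a constant factor.

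The norm $Q\in\mathbb Z[t,a,w,b]$ of $P$ is a determinant of constant order in the coordinates of $P$. It is a nonzero multiple of $P$, so it vanishes on $\Gamma_n$. Points with algebraic coordinates are dense in $\Gamma_n$, and at such points $Q$ must vanish identically in $t$. We may therefore replace $t$ by any integers. Some integers with $O(T)$ bits keep $Q$ nonzero. $\square$

*Proof of Lemma 3.6(2).* Now $\mathcal P$ has $2^{O(T)}$ members, whose degrees and coefficient sizes are $2^{O(T)}$. Suppose none of them is an annihilator.

For $P\in\mathcal P$, eliminate $y_1,\dots,y_n$ from $P(a,w,\sum_iw_iy_i)$ by successive resultants with the $F(a_i,y_i)$. This gives a polynomial $N_P(a,w)$ of degree $2^{O(T+n)}$. By Lemma 4.1(1), $N_P$ equals a product of powers of the $f(a_i)$ times the field norm of $P|_{\Gamma_n}$. Hence it is nonzero.

A sufficiently fine grid contains a point $(a^\circ,w^\circ)$, with coordinates of size $O(T+n)$, at which no $N_P$ and no $f(a_i)$ vanishes. Put $b^\circ=\sum_iw_i^\circ g(a_i^\circ)$. Then $P(a^\circ,w^\circ,b^\circ)\ne0$ for all $P\in\mathcal P$.

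Both $b^\circ$ and the roots of $P(a^\circ,w^\circ,\cdot)$ have degree and logarithmic Weil height $2^{O(T+n)}$. Liouville's inequality [6] states that distinct algebraic numbers satisfy
$$|\alpha-\beta|\ge\exp\big(-\deg\alpha\,\deg\beta\,(\mathrm{ht}(\alpha)+\mathrm{ht}(\beta)+\ln2)\big).$$
So there are rationals $b^-<b^\circ<b^+$ of size $2^{O(T+n)}$ with no such root in $[b^-,b^+]$. The two corresponding instances follow the same path and have different answers, a contradiction. $\square$

*Proof of Lemma 3.6(3).* This time, write the rational function at each node in lowest terms. Choose rational $(a^\circ,w^\circ)$ such that:

- every function keeps its degree in $b$ when $(a^\circ,w^\circ)$ is substituted;
- among the nonzero numerators and denominators, only annihilators vanish at the point $(a^\circ,w^\circ,b^\circ)\in\Gamma_n$.

These conditions exclude only a nowhere dense set.

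All instances $(a^\circ,w^\circ,b)$ with $b$ near $b^\circ$ follow the same path until they meet a function $\varphi$ whose numerator or denominator is an annihilator. They must meet one, since their answers differ. By Lemma 4.1(3), $\varphi$ has degree at least $\delta^n$ in $b$.

A univariate rational function of degree $D$ multiplies logarithmic height by $D$, up to an additive constant [6]. The size of a rational lies between its binary logarithmic height and twice that height, up to a constant. Letting the size of $b$ tend to infinity proves the claim. $\square$

## 5 From annihilators to factoring

This section proves Theorem 3.7. Interpolating between small and large primes is an idea of Lipton [17]. Our polynomials need not have rational roots, so we work in extensions of finite fields.

Let $e$ be the degree of the number field of $\mathcal O$, and put $k=e!\,\delta!\ge2$. Let $P$ be the annihilator. Consider the following experiment modulo an integer $m$.

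1. Choose a uniformly random monic polynomial $H\in(\mathbb Z/m)[t]$ of degree $k$, and let $R=(\mathbb Z/m)[t]/(H)$.
2. Choose the coordinates of $a$ uniformly in $\mathbb Z/m$. Choose $w_1,\dots,w_n,b$ uniformly in $R$.
3. Evaluate $P(a,w,b)$ in $R$, and output the gcd of $m$ and the $k$ coordinates of the result.

For a prime $p$, let $\zeta(p)$ be the probability that $P(a,w,b)=0$ when $m=p$. Asymptotic notation below refers to $n\to\infty$.

**Lemma 5.1.** *If $n^2\le p\le2^{n/(2k)}$, then $\zeta(p)\ge(1-o(1))/(2k)$.*

*Proof.* With probability at least $1/(2k)$, the polynomial $H$ is irreducible, so that $R=\mathbb F_{p^k}$. Condition on this event. Fix a prime ideal of $\mathcal O$ above $p$. Its residue field has degree at most $e$, and we embed it in $R$.

Let $\Delta(a)$ be $f(a)$ times the discriminant of $F$ with respect to $y$. This fixed nonzero polynomial stays nonzero in the residue field once $p$ is large. By the Schwartz–Zippel lemma, all $\Delta(a_i)$ are nonzero with probability $1-O(n/p)$.

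In that case each $F(a_i,\cdot)$ has $\delta$ distinct roots. They have degree at most $\delta$ over the residue field, so they lie in $R$ by the choice of $k$. Pick two of them, $y_i^0$ and $y_i^1$. By Lemma 4.1(2), $P(a,w,b)=0$ whenever
$$b=\sum_iw_iy_i^{\sigma_i}\qquad\text{for some }\sigma\in\{0,1\}^n.$$

Each of these $2^n$ events has probability $p^{-k}$. They are pairwise independent, since any two are given by linearly independent linear forms in $(w,b)$. By Chebyshev's inequality, the probability that none occurs is at most $p^k/2^n\le2^{-n/2}$. $\square$

**Lemma 5.2.** *All but at most $2^s$ primes satisfy $\zeta(p)\le2^s/p$.*

*Proof.* A fixed nonzero coefficient of $P$ has at most $2^s$ prime factors. For any other prime, $P$ is nonzero modulo $p$. Project $R$ onto the field defined by an irreducible factor of $H$. Each variable is then uniform on a set of at least $p$ elements, and the Schwartz–Zippel lemma applies. $\square$

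*Proof of Theorem 3.7.* Let $\alpha_\ell$ be the average of $\zeta(p)$ over the primes $p\le2^\ell$, and let $\ell_0=\lfloor n/(2k)\rfloor$. The two lemmas and the prime number theorem give
$$\alpha_{\ell_0}\ge\frac1{3k},\qquad\alpha_{3s}=o(1).$$

For large $\ell$, at least a third of the primes up to $2^\ell$ are at most $2^{\ell-1}$. Thus $\alpha_\ell\ge\alpha_{\ell-1}/3$. The first $\ell>\ell_0$ with $\alpha_\ell<1/(3k)$ therefore satisfies $\ell\le3s$ and $\alpha_\ell\ge1/(9k)$.

Run the experiment with $m=pq$ for random primes $p,q\le2^\ell$. If $p\ne q$, the Chinese remainder theorem splits it into independent experiments modulo $p$ and modulo $q$. The output is a proper factor exactly when one of the two values is zero and the other is not. This has probability at least
$$2\alpha_\ell(1-\alpha_\ell)-o(1)\ \ge\ \frac5{27k}-o(1).$$

The experiment takes $\mathrm{poly}(s)$ bit operations, with negligible sampling error. Since $5/27>1/6$, fixing the best random bits gives the required circuit. $\square$

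## 6 Encoding sums in convex sets and markets

This section proves Lemma 3.8.

### 6.1 Nonpolyhedral convex sets

Some coordinate projection maps the affine hull of $K$ bijectively onto a coordinate space. By imposing constraints on these coordinates only, we may assume that $K$ has an interior point.

Partition $\partial K$ into finitely many connected analytic semialgebraic manifolds [5, Proposition 2.9.10]. The pieces of dimension $d-1$ are dense in $\partial K$. At any point of such a piece, the supporting hyperplane of $K$ is the tangent hyperplane of the piece.

Suppose each of these pieces lies in a hyperplane. A segment from an interior point to a point outside $K$ meets $\partial K$, and so it crosses one of these finitely many supporting hyperplanes. Then $K$ is a polyhedron.

Hence some piece $\Sigma$ of dimension $d-1$ lies in no hyperplane. A nonzero rational polynomial vanishes on $\partial K$. One of its irreducible factors $F$ over $\overline{\mathbb Q}$ vanishes on $\Sigma$, and $\deg F\ge2$.

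Fix a point of $\Sigma$ with outer normal $\nu$. Choose a rational vector $v$ with $\nu^\top v>0$ at which the top-degree part of $F$ is nonzero. Change coordinates rationally to $(a,y)$, with $v$ as the $y$-axis.

Near the chosen point, $\Sigma$ is the graph of an analytic function $g$ on a box $U$. The nearby outer normals also have positive product with $v$, so
$$g(a)=\max\{y:(a,y)\in K\}\qquad(a\in U).$$
Moreover $\deg_yF=\deg F\ge2$, so $g$ is irrational.

Finally, $b\le\sum_iw_ig(a_i)$ holds if and only if there are $y_i$ with $(a_i,y_i)\in K$ and $\sum_iw_iy_i\ge b$. This is an instance of $\mathrm{Feas}(K)$.

### 6.2 Markets and flows

In the remaining reductions, $U=(1,2)$ and $g$ is positive. We may assume $b>0$.

**CES markets.** Good $0$ has supply $b$. For $i=1,\dots,n$, good $i$ has supply $w_i$, and buyer $i$ has budget $w_i$ and utility $(x_{i0}^\rho+a_ix_{ii}^\rho)^{1/\rho}$.

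In equilibrium all prices are positive and $x_{ii}=w_i$. Write $x_{i0}=w_i\xi_i$. Optimality gives $p_i=p_0a_i\xi_i^{1-\rho}$, so the budget and clearing conditions become
$$p_0\big(\xi_i+a_i\xi_i^{1-\rho}\big)=1,\qquad\sum_iw_i\xi_i=b.$$
Let $g(a)$ be the positive root of $\xi+a\xi^{1-\rho}=1$. The left side is increasing in $\xi$. Hence $p_0\ge1$ if and only if $b\le\sum_iw_ig(a_i)$.

To see that $g$ is irrational, write $1-\rho=u/u'$ in lowest terms. Then $u\ne u'$, and
$$a^{u'}=(1-g)^{u'}/g^u.$$
If $g$ were a rational function, comparing degrees would give $u'=\max\{u,u'\}\deg g$, and so $\deg g=1$. The zero of $g$ on the Riemann sphere would then be a pole of order $u$ of the right side. The only pole of the left side has order $u'$, a contradiction.

**Leontief markets.** Good $0$ has supply $b$. For each $i$ there are two more goods, with supplies $w_i$ and $w_ia_i$, and three buyers with budget $1$. Two of the buyers want one of these goods each. The third needs both of them and good $0$, in equal amounts.

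If we ignore the supply of good $0$, the Eisenberg–Gale program decomposes. The third buyer's utility $x$ maximizes $\log x+\log(w_i-x)+\log(w_ia_i-x)$. This gives $x=w_ig(a_i)$, where
$$g(a)=\frac{1+a-\sqrt{1-a+a^2}}3.$$
This function is irrational.

If $\sum_iw_ig(a_i)<b$, then this solution is optimal for the full program, and good $0$ is not sold out. If the sum exceeds $b$, then the constraint of good $0$ is tight at the optimum and has a positive price.

**Cubic flows.** Send $b$ units across $n+1$ parallel arcs. Arc $i$ has cost $x^3/(3w_i^2a_i)$, and arc $0$ has cost $x$. The marginal cost of arc $i$ reaches $1$ at $x=w_i\sqrt{a_i}$. So arc $0$ carries flow if and only if $b>\sum_iw_i\sqrt{a_i}$. $\square$

## 7 An extrapolation algorithm for Eisenberg–Gale programs

This section proves Theorem 3.9. Weighted central paths and the Newton steps in Lemma 7.2 are standard [15, 26]. To our knowledge, the extrapolation step of Section 7.2 is new.

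Using linear programming, delete the variables that vanish on the whole feasible region. Pad notation so that $n$ denotes the number of remaining variables. Scale the weights so that $\min_{j\in J}w_j=1$, and put $w_j=0$ for $j\notin J$.

Compute powers of two $s_j\ge1$ with $s_j\le\sqrt{w_j}\le2s_j$ for $j\in J$, and set $s_j=0$ otherwise. Repeated squaring and binary search on the exponent do this in $O(\log\log4W)$ operations per weight.

Define
$$Z=\{z=(x,y)\ge0:\ Ax=b,\ y\in\operatorname{im}A^\top\},\qquad v_j(z)=\sqrt{x_jy_j}.$$
The vector $v(z)$ is used only in the analysis. We write $xy$ for the coordinatewise product.

Every positive vector $\omega$ equals $xy$ for some $z\in Z$: maximize $\sum_j\omega_j\log x_j$ and use the optimality conditions. Likewise, an optimal primal-dual pair $z^*\in Z$ of (EG) satisfies $x^*y^*=w$.

Any two points of $Z$ satisfy $(x-x')^\top(y-y')=0$. Equivalently,
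$$\sum_j\Big(\sqrt{x_jy_j'}-\sqrt{x_j'y_j}\Big)^2=\|v(z)-v(z')\|^2. \tag{1}$$

**Lemma 7.1.** *Let $z,z'\in Z$, let $v_j(z)>0$, and let $t\ge\|v(z)-v(z')\|/v_j(z)$. Then $x'_j/x_j$ and $y'_j/y_j$ are at most $(1+2t)^2$. If $t\le1$, both are within $8t$ of $1$.*

*Proof.* The square roots of the two ratios differ by at most $t$, by (1). Their product is $v_j(z')/v_j(z)$, which is within $t$ of $1$. So both square roots are within $2t$ of $1$. $\square$

### 7.1 Centered points

Call $z\in Z$ *$r$-centered* if
$$w_j+r^2\le x_jy_j\le w_j+3r^2\qquad\text{for all }j.$$
Thus $z^*$ is $0$-centered. If $z$ is $r$-centered with $r>0$, and $z'$ is $r'$-centered with $r'\le r$, then Lemma 7.1 gives
$$\|v(z)-v(z')\|\le2\sqrt n\,r\qquad\text{and}\qquad z'\le25n\,z. \tag{2}$$

**Lemma 7.2.** *Let $z\in Z$, $r>0$ and $M\ge2n$ satisfy $\|v(z)-\sqrt w\|\le Mr$. Then an $r$-centered point can be computed with $\mathrm{poly}(n,M)$ operations.*

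*Proof.* Let $z^c\in Z$ have products $w_j+2r^2$. Then $\|v(z)-v(z^c)\|\le2Mr$.

*Finding a point with no small products.* Call $j$ *big* if $s_j\ge4Mr$, and *small* otherwise. A big $j$ has $s_j/2\le v_j(z)\le3s_j$. A small $j$ has $v_j(z),v_j(z^c)\le9Mr$. Let $Z'$ consist of the points $z'\in Z$ with
$$\Big|\frac{x_j'}{x_j}-1\Big|,\ \Big|\frac{y_j'}{y_j}-1\Big|\le\frac{32Mr}{s_j}\quad(j\text{ big}),\qquad\sum_{j\text{ small}}(x_jy_j'+x_j'y_j)\le166\,nM^2r^2.$$
By Lemma 7.1 and (1), the polyhedron $Z'$ contains $z^c$.

Take any $z'\in Z'$. For big $j$, we have
$$|v_j(z')-v_j(z)|=O(Mr),\qquad|(x_j'-x_j)(y_j'-y_j)|=O(M^2r^2).$$
Orthogonality then gives $\sum_{j\text{ small}}x_j'y_j'=O(nM^2r^2)$. Hence $\|v(z')-\sqrt w\|=O(\sqrt n\,Mr)$ throughout $Z'$. In particular, $Z'$ is bounded, by Lemma 7.1 applied at $z^c$.

Maximize each of the $2n$ coordinates over $Z'$, and let $\bar z$ be the average of the maximizers. Then $\bar z\ge z^c/(2n)$. So all products of $\bar z$ are at least $\mu:=r^2/(4n^2)$.

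*Newton steps.* Let $\omega^0=\bar x\bar y$, and let $\omega^1$ have entries $w_j+2r^2$. Both vectors are at least $\mu$ in every coordinate, and their square roots are at distance $O(\sqrt n\,Mr)$. Consequently
$$\sum_j\frac{(\omega^1_j-\omega^0_j)^2}{\min\{\omega_j^0,\omega^1_j\}}\le Q^2\mu$$
for an integer $Q=O(n^3M^2)$.

Move a target $\omega$ from $\omega^0$ to $\omega^1$ in $10Q$ equal steps. Starting from $\bar z$, we maintain a positive point $(x,y)\in Z$ with $\|xy-\omega\|_1\le\mu/10$. For the next target $\omega^+$, solve
$$y\,\Delta x+x\,\Delta y=\omega^+-xy,\qquad A\Delta x=0,\qquad\Delta y\in\operatorname{im}A^\top.$$
By orthogonality and the choice of step length,
$$\sum_j\Big(\frac{y_j}{x_j}\Delta x_j^2+\frac{x_j}{y_j}\Delta y_j^2\Big)=\sum_j\frac{(\omega_j^+-x_jy_j)^2}{x_jy_j}\le\frac\mu{20}.$$
Since $x_jy_j\ge0.9\mu$, the full step keeps the point positive. The new error is $\|\Delta x\,\Delta y\|_1\le\mu/40$, so the invariant is maintained. The final point is $r$-centered. $\square$

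We denote this subroutine by $\mathrm{Center}(z,r)$. It will always be called with $M=\mathrm{poly}(n)$.

### 7.2 A phase

A *phase* turns an $\bar r$-centered point into an $\underline r$-centered point, where $0<\underline r<\bar r$. We require every index $j$ to be either *heavy*, meaning $s_j\ge\bar r$, or *light*, meaning $s_j\le\underline r$. For a light $j$, we call $x_j$ and $y_j$ light coordinates.

Suppose we have an earlier $r^\circ$-centered point $z^\circ$ and a current $r$-centered point $z$, with
$$\underline r<r\le r^\circ/(2n),\qquad r^\circ\le\bar r.$$
We predict that each light coordinate will shrink once more by the factor it shrank from $z^\circ$ to $z$. The heavy coordinates are linearized at $z$.

For heavy $j$, put $\tau_j=17nr/s_j$, $\alpha_j=x_j'/x_j-1$ and $\beta_j=y_j'/y_j-1$. We search for $z'\in Z$ satisfying the linear constraints
$$\begin{aligned}
z'_k&\le(25n)^3\,z_k^2/z_k^\circ&&\text{for every light coordinate }k,\\
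|\alpha_j|,\,|\beta_j|&\le\tau_j,\qquad|\alpha_j+\beta_j|\le\tau_j^2&&\text{for every heavy index }j.
\end{aligned}\tag{3}$$

> **Algorithm 1: Phase**$(z,\bar r,\underline r)$
>
> 1. Set $r\leftarrow\bar r$.
> 2. While $r>\underline r$:
>    - (a) Set $(z^\circ,r^\circ)\leftarrow(z,r)$.
>    - (b) Set $r\leftarrow\max\{r/(2n),\underline r\}$ and $z\leftarrow\mathrm{Center}(z,r)$.
>    - (c) While $r>\underline r$ and (3) has a solution $z'$: set $r\leftarrow\max\{r^2/r^\circ,\underline r\}$ and $z\leftarrow\mathrm{Center}(z',r)$.
> 3. Return $z$.

For the analysis, fix an $\underline r$-centered point $\hat z$.

**Lemma 7.3.** *Every solution of (3) satisfies $\|v(z')-\sqrt w\|\le\mathrm{poly}(n)\max\{r^2/r^\circ,\underline r\}$. Moreover, $\hat z$ satisfies the constraints of (3) for the heavy indices.*

*Proof.* For light $j$, we have $x_jy_j\le7r^2$ and $x_j^\circ y_j^\circ\ge(r^\circ)^2$. Thus $v_j(z')\le7(25n)^3r^2/r^\circ$. Also $\sqrt{w_j}\le2\underline r$.

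For heavy $j$, we have $x_j'y_j'=x_jy_j(1+\alpha_j+\beta_j+\alpha_j\beta_j)$ and $x_jy_j\le7s_j^2$. Hence $|x_j'y_j'-w_j|=O(n^2r^2)$. Since $\sqrt{w_j}\ge r^\circ$, it follows that $|v_j(z')-\sqrt{w_j}|=O(n^2r^2/r^\circ)$. This proves the first claim.

Now take $z'=\hat z$. By (2), Lemma 7.1 applies to a heavy $j$ with $t=2\sqrt n\,r/s_j\le1$. It gives $|\alpha_j|,|\beta_j|\le16nr/s_j$. The products $\hat x_j\hat y_j$ and $x_jy_j$ differ by at most $3r^2$, so
$$|\alpha_j+\beta_j|\le\frac{3r^2}{s_j^2}+|\alpha_j\beta_j|\le\tau_j^2.\qquad\square$$

**Lemma 7.4.** *A phase takes $\mathrm{poly}(n)\log^2D$ operations, where $D=2+\log(\bar r/\underline r)$.*

*Proof.* Every call to Center has $M=\mathrm{poly}(n)$. In step (b) this follows from the definition of a centered point, and in step (c) from Lemma 7.3.

Each iteration of the inner loop doubles $\log(r^\circ/r)$ or ends the phase. So the inner loop has $O(\log D)$ iterations. It remains to count the iterations of the outer loop.

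Let $\kappa=\log(25n)$. For a light coordinate $k$, define
$$\lambda_k(z)=\kappa+\log(z_k/\hat z_k).$$
By (2), this potential is nonnegative at every iterate. Also by (2), its value at an iterate exceeds its value at any earlier iterate by at most $\kappa$.

Let $k'$ be the coordinate paired with $k$. Since $\hat z_k\hat z_{k'}\ge\underline r^2$, $\hat z_{k'}\le25nz_{k'}$ and $z_kz_{k'}\le7\bar r^2$, we have $\lambda_k=O(\kappa+D)$ at every iterate.

Every outer iteration except the last ends because (3) is infeasible. By Lemma 7.3, $\hat z$ must then violate the constraint of some light coordinate $k$. Taking logarithms in $\hat z_k>(25n)^3z_k^2/z_k^\circ$ gives
$$\lambda_k(z)<\tfrac12\lambda_k(z^\circ)-\kappa.$$
Thus $\lambda_k(z^\circ)>2\kappa$, and from now on $\lambda_k$ stays below $\lambda_k(z^\circ)/2$. This can happen only $O(\log(\kappa+D))$ times for each of the at most $2n$ light coordinates. $\square$

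*Proof of Theorem 3.9.* Take any feasible $x$, together with $y=0$. For $r=\max_js_j$, this point satisfies the condition of Lemma 7.2 with $M=2n$. So we obtain an $r$-centered point.

List the distinct positive values $s_j$ in decreasing order, followed by $\varepsilon/(16n)$. Run one phase for each consecutive pair in the list. There are at most $n$ phases, and each has $D=O(\log(4nW/\varepsilon))$. Lemma 7.4 gives the claimed operation count.

The final point has $v_j(z)\ge1$ for $j\in J$. By (2) and Lemma 7.1, applied with $z'=z^*$, we get $|x_j^*/x_j-1|\le\varepsilon$. $\square$

## 8 Conclusions

Assuming that factoring is hard, linear programming is the only convex feasibility problem of the form $\mathrm{Feas}(K)$ that can be solved with polynomially many arithmetic operations. Likewise, the theorem of Garg and Végh extends to no rational CES exponent other than Cobb–Douglas. For Eisenberg–Gale programs, the dependence on the encoding length cannot be removed, but it can be reduced to $\log^2L$.

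The results have limits. Apart from Theorem 3.4, the lower bounds are conditional. They do not cover algorithms that extract roots at unit cost, for which our particular instances are easy. Nor do they cover algorithms that use numerators and denominators separately. They say nothing against polynomial-time algorithms in the Turing model, or against strongly polynomial algorithms for rational convex programs.

Two further questions remain. The first is to close the gap between $(\log L)^{1-\varepsilon}$ and $\log^2L$ in Theorem 3.3. The second is whether semidefinite feasibility can be decided with $\mathrm{poly}(n,\log L)$ arithmetic operations.
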